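# Equal multiplicative orders modulo a prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schinzel and Wójcik asked whether three or more rational numbers have the same multiplicative order modulo infinitely many primes. We answer this affirmatively for every finite set of positive rationals different from 1, and of positive real radicals different from 1, without the Riemann hypothesis. For rationals of arbitrary sign, a character sum decides the problem among the primes $p\equiv 11 \bmod 12$. The analytic input consists of two theorems from a recent preprint of OpenAI.

## 1. Introduction

Schinzel and Wójcik [14] proved in 1992 that any two rational numbers different from $0,\pm1$ have the same multiplicative order modulo infinitely many primes. They asked what happens for three numbers. More generally, given $a_1,\dots,a_r\in\mathbf Q^*\setminus\{\pm1\}$, one wants to know whether infinitely many primes $p$ satisfy

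$$\operatorname{ord}_p(a_1)=\operatorname{ord}_p(a_2)=\dots=\operatorname{ord}_p(a_r). \tag{1.1}$$

For $r\ge3$ there can be an algebraic obstruction. If $2$ and $4$ have the same order modulo an odd prime, that order is odd, and then the order of $-2$ is even. For positive $a_i$ no obstruction is expected.

The known general results are conditional. Wójcik [16] obtained 1.1 from Schinzel's Hypothesis H when the $a_i$ generate a torsion-free group. Under the generalized Riemann hypothesis (GRH), Pappalardi and Susa [13] showed that the primes satisfying 1.1 have a density, and Järviniemi [5] determined when there are infinitely many. The sieve methods of Gupta–Murty [2] and Heath-Brown [3] need no hypothesis, but they do not apply to prescribed numbers.

A recent preprint of OpenAI [11] proves that every integer other than $-1$ or a square is a primitive root modulo infinitely many primes. Its companion [12] deduces from the results of [11] that any finite set of *prime* numbers consists of simultaneous primitive roots infinitely often. This gives 1.1 for prime $a_i$. Primitive roots cannot give it in general: $2$, $3$ and $6$ are never all primitive roots.

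We prove that for arbitrary positive rationals $a_1,\dots,a_r\ne1$, whatever their multiplicative relations, one has

$$\#\Bigl\{p\in(x,2x):\ \operatorname{ord}_p(a_i)=\frac{p-1}2\ \text{ for all } i\Bigr\}\gg\frac{x}{(\log x)^2} \tag{1.2}$$

for all large $x$. In particular, for every $y$ there are infinitely many primes modulo which $2,3,4,\dots,y$ all have the same order.

Two limitations should be stated. First, the deep analytic work is that of [11]. We quote two of its results, and do not reprove them. Second, we do not settle 1.1 for all tuples containing negative numbers.

Section 2 states the results quoted, and derives a splitting estimate that is uniform in the radicand. Section 3 removes the odd part of the index simultaneously for all numbers of moderate height in an abelian number field. Section 4 handles the prime 2 and proves 1.2, together with the criterion for arbitrary signs. Section 5 treats irrational numbers, and Section 6 describes what remains open.

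## 2. Complete splitting in radical extensions

We write $\mathcal L=\log x$, and $h$ for the absolute logarithmic Weil height. Let $M$ be a positive multiple of 8. We call a class $u \bmod M$ *admissible* if

$$\gcd(u,M)=1\qquad\text{and}\qquad c(u):=\gcd(u-1,M)\in\{2,4\}. \tag{2.1}$$

For a class prime to $M$, this means that $u\not\equiv1 \bmod 8$ and $u\not\equiv 1 \bmod \ell$ for all odd primes $\ell\mid M$. The class $u=-1$ is always admissible, with $c(u)=2$.

We use the following two results.

**2.2. Theorem** [11, Section 1]. *Let $F$ be a cyclotomic field containing $\mu_{12}$, and put $\delta=10^{-6}$. The $L$-function of a finite order Hecke character of $F$ has no zeros in $\operatorname{Re}s>1-\delta$.*

**2.3. Theorem** [11, Section 2, "Primes with controlled predecessors"]. *Let $u \bmod M$ be admissible. For all large $x$, there are $\gg_{M,u}x/\mathcal L^2$ primes $p\in(x,2x)$ with*

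$$p\equiv u \bmod M,\qquad p-1=c(u)\,mQ,$$

*where $Q>x^{0.9}$ is prime and all prime factors of $m$ lie between $\exp(\mathcal L^{0.1})$ and $\exp(\mathcal L^{0.3})$.*

In [11], Theorem 2.2 is used to bound the number of primes that split in $\mathbf Q(\mu_q,a^{1/q})$ for a fixed integer $a$. We need such a bound when $a$ is algebraic and varies with $x$. We start from a standard consequence of the explicit formula.

**2.4. Lemma.** *Let $L$ be a number field of degree $n$ and discriminant $D_L$, and suppose that $\zeta_L$ has no zeros in $\operatorname{Re}s>1-\delta$. For $x\ge2$, the number of primes of $L$ with norm in $(x,2x)$ is*

$$\ll x+x^{1-\delta}(n+\log|D_L|),$$

*with an absolute implied constant.*

**Proof.** Fix a smooth function $w\ge0$ supported in $[1/2,3]$, with $w\ge1$ on $[1,2]$. Its Mellin transform $W$ is entire, and it is $O((1+|\operatorname{Im}s|)^{-3})$ in the strip $-1/2\le\operatorname{Re}s\le2$.

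Both the number of non-trivial zeros $\rho$ of $\zeta_L$ with $|\operatorname{Im}\rho-t|\le1$ and the value $|\zeta_L'/\zeta_L(-\tfrac12+it)|$ are $O(\log|D_L|+n\log(|t|+2))$; see [6, Sections 5 and 6]. The order of $\zeta_L$ at $0$ is less than $n$. Mellin inversion and a shift of the contour to $\operatorname{Re}s=-1/2$ therefore give

$$\sum_{\mathfrak a}\Lambda(\mathfrak a)\,w(\mathrm N\mathfrak a/x)=W(1)x-\sum_\rho W(\rho)x^\rho+O(n+\log|D_L|).$$

As $|x^\rho|\le x^{1-\delta}$, the sum over $\rho$ is $O(x^{1-\delta}(n+\log|D_L|))$. All terms on the left are non-negative, and each prime with norm in $(x,2x)$ contributes at least $\log 2$. ∎

Now fix an abelian number field $K$ of degree $k$. Until the end of Section 3, implied constants may depend on $K$. For a prime $\mathfrak p$ of $K$ and a $\mathfrak p$-unit $a$, the *index* of $a$ at $\mathfrak p$ is the index of $\langle a \bmod \mathfrak p\rangle$ in the multiplicative group of the residue field.

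**2.5. Lemma.** *Let $q$ be an odd prime, and suppose that $a\in K^*$ is not a $q$-th power in $K$. The number of degree one primes $\mathfrak p$ of $K$ with norm in $(x,2x)$ at which $a$ is a unit of index divisible by $q$ is*

$$\ll x/q^2+x^{1-\delta}q\,(1+h(a)).$$

**Proof.** Put $N=K(\mu_q)$ and $L=N(a^{1/q})$. The polynomial $X^q-a$ is irreducible over $K$, and $[N:K]$ is prime to $q$. Hence

$$q(q-1)/k\le[L:K]\le q(q-1).$$

Let $F$ be a cyclotomic field containing $N$ and $\mu_{12}$. The extension $F\subset LF$ is cyclic, so $\zeta_{LF}$ is a product of $L$-functions to which 2.2 applies. The extension $L\subset LF$ is abelian, so $\zeta_{LF}/\zeta_L$ is entire. It follows that $\zeta_L$ has no zeros in $\operatorname{Re}s>1-\delta$.

To bound $D_L$, let $d>0$ be the leading coefficient of the minimal polynomial of $a$ over $\mathbf Z$. The number $\beta=d\,a^{1/q}$ is an algebraic integer generating $L$ over $N$. Its conjugates are bounded in absolute value by the Mahler measure of $a$, which is at most $e^{kh(a)}$. The different of $L/N$ divides $q\beta^{q-1}$, and $\log|D_N|\ll q\log q$. This yields

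$$\log|D_L|\le q\log|D_N|+[L:\mathbf Q]\bigl(\log q+(q-1)k\,h(a)\bigr)\ll q^3(1+h(a)).$$

If $\mathfrak p$ is counted in the lemma, its norm $p$ is congruent to $1 \bmod q$, and $X^q-a$ has $q$ distinct roots modulo $\mathfrak p$. So $\mathfrak p$ splits completely in $L$, into $[L:K]\gg q^2$ primes of norm $p$. Dividing the bound of 2.4 by $[L:K]$ finishes the proof. ∎

## 3. The odd part of the index

Following Hooley [4] and the reduction in [11, Section 2], we exclude the odd prime divisors of the index one at a time. The error terms turn out to be so small that they can be summed over a growing family of bases.

**3.1. Theorem.** *Let $K$ be an abelian number field, and $u \bmod M$ an admissible class such that all primes $p\equiv u \bmod M$ split completely in $K$. For all large $x$, there are $\gg x/\mathcal L^2$ primes $p\equiv u \bmod M$ in $(x,2x)$ with the following property.*

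*Every $a\in K^*$ that is not a root of unity and has $h(a)\le\mathcal L^{1/11}$ is a unit of index dividing $c(u)$ at every prime $\mathfrak p\mid p$ of $K$.*

**Proof.** Let $\mathcal P$ be the set of primes provided by 2.3, and $\mathcal A$ the set of elements $a$ in the statement. The minimal polynomial over $\mathbf Z$ of an element of $\mathcal A$ has degree at most $k$ and coefficients bounded by $2^k\exp(k\mathcal L^{1/11})$. Thus

$$\#\mathcal A\le\exp\bigl(O(\mathcal L^{1/11})\bigr). \tag{3.2}$$

If $a$ is not a unit at some $\mathfrak p\mid p$, then $h(a)\ge(\log p)/k$. For large $x$, all elements of $\mathcal A$ are therefore units at all primes over $\mathcal P$.

Fix $a\in\mathcal A$. Call $p\in\mathcal P$ *bad for $a$* if the index of $a$ at some $\mathfrak p\mid p$ has an odd prime factor $q$. With $p-1=c(u)mQ$ as in 2.3, we have $q=Q$ or $q\mid m$.

If $q=Q$, the order $j$ of $a \bmod \mathfrak p$ divides $(p-1)/Q<2x^{0.1}$. The element $a^j-1$ is non-zero, so the primes $\mathfrak p$ at which it has positive valuation satisfy

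$$\sum_{\mathfrak p}\log\mathrm N\mathfrak p\le k\,h(a^j-1)\le k\bigl(j\,h(a)+\log2\bigr).$$

Summing over $j<2x^{0.1}$, we find $O(x^{0.2}\mathcal L)$ bad primes of this kind.

If $q\mid m$, then $\exp(\mathcal L^{0.1})<q<\exp(\mathcal L^{0.3})$. By Northcott's theorem, the elements of $K^*$ of infinite order have height at least some $\eta_K>0$. If $a$ were a $q$-th power in $K$, we would have $h(a)\ge q\eta_K$, which is false for large $x$. So 2.5 applies. Summing its bound over $q$, we find that the number of bad primes of the second kind is

$$\ll x\exp(-\mathcal L^{0.1})+x^{1-\delta}\mathcal L\exp(2\mathcal L^{0.3}).$$

In total, $O(x\exp(-\mathcal L^{0.1}))$ primes are bad for $a$, uniformly in $a\in\mathcal A$. By 3.2, the number of primes that are bad for at least one $a\in\mathcal A$ is

$$\ll x\exp\bigl(O(\mathcal L^{1/11})-\mathcal L^{1/10}\bigr)=o(x/\mathcal L^2).$$

For the remaining $p\in\mathcal P$, every index under consideration is a power of 2 dividing $p-1$. As $mQ$ is odd for large $x$, it divides $c(u)$. ∎

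## 4. Equal orders of rational numbers

For $K=\mathbf Q$ and $c(u)=2$, Theorem 3.1 produces primes $p$ at which the order of $a$ is determined by its Legendre symbol:

$$\operatorname{ord}_p(a)=\begin{cases}(p-1)/2&\text{if }\left(\frac ap\right)=1,\\[2pt] p-1&\text{if }\left(\frac ap\right)=-1.\end{cases} \tag{4.1}$$

It remains to find out which systems of Legendre symbols are compatible with an admissible class.

Let $S$ be a finite set of primes containing 2 and 3, let $U\subset\mathbf Q^*$ be the group of $S$-units, and put $M=4\prod_{\ell\in S}\ell$. By quadratic reciprocity, each $u\in(\mathbf Z/M\mathbf Z)^*$ defines a character

$$\chi_u:U\to\{\pm1\},\qquad \chi_u(a)=\Bigl(\frac ap\Bigr)\quad\text{for primes } p\equiv u \bmod M.$$

Only the primes 2 and 3 can prevent a given character from coming from an admissible class. For a single base this is observed in [11, Section 2]. The special role of $-3$ is familiar from the vanishing criterion for simultaneous primitive roots of Matthews [8], in the form given by Moree and Stevenhagen [10, Section 6].

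**4.2. Lemma.** *A character $\chi:U\to\{\pm1\}$ equals $\chi_u$ for an admissible class $u \bmod M$ if and only if $\chi(-3)=-1$ and $(\chi(-1),\chi(2))\ne(1,1)$. For such $u$, we have $c(u)=2$ if and only if $\chi(-1)=-1$.*

**Proof.** An $\mathbf F_2$-basis of $U/U^2$ consists of $-1$, $2$ and the numbers $\ell^*=(-1)^{(\ell-1)/2}\ell$ for odd $\ell\in S$.

The pair $(\chi_u(-1),\chi_u(2))$ depends only on $u \bmod 8$. It assumes each of its four possible values once, and the value $(1,1)$ belongs to $u\equiv1 \bmod 8$.

For odd $\ell$, we have $\chi_u(\ell^*)=\left(\frac u\ell\right)$. If $\ell\ge5$, both signs are assumed on classes $u\not\equiv1 \bmod \ell$: take $4$, or any non-residue. If $\ell=3$, the only available class is $2$, and it gives $\chi_u(-3)=-1$.

The first statement now follows from the Chinese remainder theorem. The second holds because both conditions mean $u\equiv3 \bmod 4$. ∎

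The sign character of $U$ satisfies the conditions of the lemma. It equals $\chi_{-1}$, as one checks on the basis above. This settles the problem of Schinzel and Wójcik for positive numbers.

**4.3. Theorem.** *Let $a_1,\dots,a_r$ be positive rational numbers different from 1. For all large $x$, there are $\gg x/(\log x)^2$ primes $p\in(x,2x)$ with*

$$\operatorname{ord}_p(a_1)=\dots=\operatorname{ord}_p(a_r)=\frac{p-1}2.$$

*These primes may be taken congruent to $-1$ modulo any given positive integer.*

**Proof.** Choose $S$ such that $U$ contains all $a_i$, and let $M'$ be a multiple of $M$ and of the given integer. Apply 3.1 with $K=\mathbf Q$ and the class $-1 \bmod M'$. For large $x$ we have $h(a_i)\le\mathcal L^{1/11}$ for all $i$, so 4.1 holds for each $a_i$ at the primes obtained. As $a_i$ is positive, we have $\left(\frac{a_i}p\right)=\chi_{-1}(a_i)=1$. ∎

For these primes, the numbers $-a_1,\dots,-a_r$ are simultaneous primitive roots.

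We now allow arbitrary signs. For $I\subset\{1,\dots,r\}$, put $a_I=\prod_{i\in I}a_i$. The collection

$$\mathcal I=\bigl\{I:\ |a_I|\in\mathbf Q^{*2}\cup3\,\mathbf Q^{*2}\bigr\}$$

is a group under symmetric difference. For $\varepsilon=\pm1$, the map $I\mapsto\varepsilon^{\#I}\operatorname{sgn}(a_I)$ is a character of this group. The sum

$$E(\varepsilon)=\sum_{I\in\mathcal I}\varepsilon^{\#I}\operatorname{sgn}(a_I) \tag{4.4}$$

therefore equals $\#\mathcal I$ if this character is trivial, and $0$ otherwise. It is an entanglement factor of the kind studied in [10].

**4.5. Theorem.** *For $a_1,\dots,a_r\in\mathbf Q^*\setminus\{\pm1\}$, the following are equivalent:*

(a) *there is a prime $p\equiv11 \bmod 12$ at which the $a_i$ are units of equal order;*

(b) *$E(1)+E(-1)>0$;*

(c) *for all large $x$, there are $\gg x/(\log x)^2$ primes $p\equiv11 \bmod 12$ in $(x,2x)$ that satisfy* 1.1.

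**Proof.** Let $p$ be as in (a). Since $p\equiv3 \bmod 4$, the squares in $\mathbf F_p^*$ are the elements of odd order, so all $a_i$ have the same Legendre symbol $\varepsilon$. From $\left(\frac{-1}p\right)=-1$ and $\left(\frac3p\right)=1$ we obtain

$$\varepsilon^{\#I}=\Bigl(\frac{a_I}p\Bigr)=\operatorname{sgn}(a_I)\qquad\text{for all } I\in\mathcal I.$$

So $E(\varepsilon)>0$, which proves (b).

Assume (b). Choose $\varepsilon$ with $E(\varepsilon)>0$, and $S$ such that $U$ contains all $a_i$. Consider the assignment

$$-1\mapsto-1,\qquad 3\mapsto1,\qquad a_i\mapsto\varepsilon.$$

A relation between the classes of these elements in $U/U^2$ has the form $(-1)^s3^ta_I\in U^2$. It implies $I\in\mathcal I$ and $\operatorname{sgn}(a_I)=(-1)^s$, and hence $(-1)^s\varepsilon^{\#I}=1$. The assignment thus respects all relations, and extends to a character $\chi:U\to\{\pm1\}$.

We have $\chi(-1)=\chi(-3)=-1$. By 4.2, there is an admissible class $u$ with $\chi_u=\chi$ and $c(u)=2$, and it satisfies $u\equiv11 \bmod 12$. Now 3.1 and 4.1 give (c). Finally, (c) implies (a). ∎

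The classes with $c(u)=4$ give further cases of 1.1.

**4.6. Theorem.** *Suppose that $a_1,\dots,a_r\in\mathbf Q^*\setminus\{\pm1\}$ are all quadratic non-residues modulo a single prime $p_0\equiv5$, $11$ or $23 \bmod 24$. Then, for all large $x$, they are simultaneous primitive roots modulo $\gg x/(\log x)^2$ primes in $(x,2x)$.*

**Proof.** Let $S$ consist of 2, 3 and the primes occurring in the $a_i$. Then $p_0\notin S$, and the Legendre symbol modulo $p_0$ is a character of $U$ satisfying the conditions of 4.2. Write it as $\chi_u$ with $u$ admissible. At the primes provided by 3.1, the index of $a_i$ divides 4. It is also odd, because $\chi_u(a_i)=-1$. ∎

## 5. Equal orders of algebraic numbers

The question 1.1 makes sense for the primes of any number field. We first consider fields generated by real radicals. These are rarely abelian, so 3.1 does not apply to them directly. However, all linear relations between real radicals come from multiplicative ones, and this enables us to lift the primes of 4.3.

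**5.1. Theorem.** *Let $\alpha_1,\dots,\alpha_r\ne1$ be positive real numbers with $\alpha_i^n\in\mathbf Q$ for some $n\ge1$. For all large $x$, the field $K=\mathbf Q(\alpha_1,\dots,\alpha_r)$ has $\gg x/(\log x)^2$ degree one primes of norm $p\in(x,2x)$ modulo which every $\alpha_i$ has order $(p-1)/2$.*

**Proof.** Choose $S$ such that it contains the prime factors of $6n$, and such that $U$ contains all $\alpha_i^n$. Let $U^+$ be the group of positive elements of $U$, and put $\Gamma=\langle U^+,\alpha_1,\dots,\alpha_r\rangle$. Then $\Gamma^n\subset U^+$ and $\Gamma\cap\mathbf Q=U^+$.

By the theorem of Besicovitch and Mordell [1, 9], positive real radicals of rational numbers with pairwise irrational quotients are linearly independent over $\mathbf Q$. The ring $R=\mathbf Z[1/M][\Gamma]$ is therefore free over $\mathbf Z[1/M]$ on a set of representatives of $\Gamma/U^+$. It follows that for $p\nmid M$, every homomorphism $\Gamma\to\mathbf F_p^*$ that is the reduction map on $U^+$ extends to a ring homomorphism $R\to\mathbf F_p$.

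Let $p\equiv-1 \bmod M$ be a prime provided by 4.3 for the numbers $\alpha_i^n$. The group $C\subset\mathbf F_p^*$ of squares contains the reduction of $U^+$, and its order $(p-1)/2$ is prime to $n$. For $\gamma\in\Gamma$, let $\rho(\gamma)$ be the unique $n$-th root of $\gamma^n \bmod p$ in $C$. Then $\rho$ is a homomorphism extending the reduction map on $U^+$. The element $\rho(\alpha_i)$ has the same order as $\alpha_i^n \bmod p$, namely $(p-1)/2$.

The ring $R$ has finite index in $\mathcal O_K[1/M]$. For $p$ not dividing this index, the homomorphism $R\to\mathbf F_p$ extending $\rho$ is reduction modulo a degree one prime of $K$. ∎

In a real abelian field we can take arbitrary elements, but we lose control of their signs.

**5.2. Theorem.** *Let $K$ be a real abelian number field, and $a_1,\dots,a_r\in K^*\setminus\{\pm1\}$. For all large $x$, there are $\gg x/(\log x)^2$ primes $p\in(x,2x)$ that split completely in $K$ and have the following property. Modulo each $\mathfrak p\mid p$, every $a_i^2$ has order $(p-1)/2$, and exactly one of $a_i$ and $-a_i$ is a primitive root.*

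**Proof.** Let $M$ be 8 times the conductor of $K$. As $K$ is real, the primes $p\equiv-1 \bmod M$ split completely in it. By 3.1, we may assume that each of the numbers $\pm a_i$ has index 1 or 2 at every $\mathfrak p\mid p$. Since $p\equiv3 \bmod 4$, exactly one of $a_i$ and $-a_i$ is a non-square modulo $\mathfrak p$. That one is a primitive root, and its square has order $(p-1)/2$. ∎

As an example, take for $a_1,a_2$ the two roots of $X^2-X-1$. Their product is $-1$, so one of them is a non-square modulo $\mathfrak p$, and hence a primitive root. Infinitely many primes therefore have a Fibonacci primitive root in the sense of Shanks [15]. Lenstra [7] proved this under GRH, with the exact density.

## 6. The remaining cases

The primes in 2.3 are never congruent to $1 \bmod 3$ or $1 \bmod 8$, and we can impose only congruence conditions on them. For positive numbers, Theorem 4.3 shows that this costs nothing. For numbers of mixed sign it can matter.

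Take the triple $(-3,4,5)$, and a prime $p>5$. If $p\equiv2 \bmod 3$, then $-3$ has odd index and $4$ has even index. So 1.1 forces $p\equiv1 \bmod 3$. For the triple $(-16,256,3)$, the relation $256=(-16)^2$ shows that a common order must be odd. Then $-16$ is a fourth power modulo $p$, and hence so is $-1$. This forces $p\equiv1 \bmod 8$.

Both triples generate torsion-free groups, so Hypothesis H implies 1.1 for infinitely many $p$ by [16]. We do not prove this. To treat all signed tuples by the present method, one would need a version of 2.3 with an arbitrary fixed even number in the place of $c(u)$, and with a prescribed Frobenius class in a fixed Kummer extension.
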